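\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Abar}{\overline{\mathcal{A}}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Ybar}{\overline{Y}}
\DeclareMathOperator{\CH}{CH}
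\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title{Boundary strata and tautological classes on minimal compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hodge bundle on the moduli space of principally polarized abelian varieties does not in general extend to the Satake compactification. We show that its Chern classes nevertheless descend to the operational Chow ring of this compactification in characteristic zero. We deduce the conjecture of Ekedahl and van der Geer that the Chow class of every boundary stratum is an explicit multiple of a product of $\lambda$-classes, and we determine all relations among the $\lambda$-classes on the loci of bounded torus rank. We also prove a homological analogue of the conjecture for the Baily--Borel compactification of an arbitrary irreducible locally symmetric variety.
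\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}
In \cite{EvdG}, continuing van der Geer's study \cite{vdG} of the Chern classes $\lambda_1,\ldots,\lambda_g$ of the Hodge bundle, Ekedahl and van der Geer compare tautological classes on three spaces:
\begin{itemize}
\item the \emph{moduli stack} $\calA_g$ of principally polarized abelian varieties of dimension $g$, on which $\lambda_g$ vanishes rationally;
\item a \emph{toroidal compactification} $\Abar_g$, on which the products $\lambda_\alpha=\prod_{j\in\alpha}\lambda_j$, for $\alpha\subseteq\{1,\ldots,g\}$, form a basis of the tautological ring; and
\item the \emph{Satake} or \emph{minimal compactification} $A_g^*=A_g\sqcup A_{g-1}\sqcup\cdots\sqcup A_0$, on which the pushforwards $\ell_\alpha$ of the $\lambda_\alpha$ span the \emph{tautological module}.
\end{itemize}
They conjecture in \cite[Section 3]{EvdG} that the class of the closed boundary stratum $A_{g-i}^*$ in the rational Chow group of $A_g^*$ is a multiple of $\ell_{\{g-i+1,\ldots,g\}}$, with a factor given by special values of the Riemann zeta function. They prove this for $i=1,2$, as well as in positive characteristic, where the $\lambda$-classes are proportional to the classes of the $p$-rank strata.

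In characteristic zero the $p$-rank strata are not available. One would like to argue by induction on $i$, but a cycle on the boundary of $\Abar_g$ that represents $\lambda_g$ may have components over all the deeper strata, and there is no Hodge bundle on $A_g^*$ to which one could apply the projection formula. We illustrate this in Section~\ref{intro_examples}.

In this note we show that the projection formula holds regardless. The generic point of a variety mapping to $A_g^*$ lands in a unique stratum $A_h$, and the Chern classes of the Hodge bundle on that variety can be computed in genus $h$. As a consequence, the $\lambda$-classes act on the Chow groups of $A_g^*$, compatibly with the inclusions of the boundary strata.

The article is organized as follows. In Section~\ref{section_hodge} we compare the Hodge bundles of semi-abelian schemes with the same generic abelian part. In Section~\ref{section_operational} we construct the $\lambda$-classes on $A_g^*$. In Section~\ref{section_siegel} we prove the conjecture and draw some consequences, and in Section~\ref{section_general} we treat general locally symmetric varieties by a different method. Write $[A_h^*]_Q$ for the pushforward of the fundamental class of the stack $\Abar_h$, so that $[A_h^*]_Q=\frac12[A_h^*]$ for $h\geq1$ and $[A_0^*]_Q$ is the class of a point. Our results may then be stated as follows (see Theorems~\ref{thm_descent}, \ref{thm_strata}, and \ref{thm_general} for the precise versions).

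\begin{theorem}\label{thm_main}
Over the complex numbers the following hold.
\begin{enumerate}[(i)]
\item The classes $\lambda_1,\ldots,\lambda_g$ descend uniquely to the rational operational Chow ring of $A_g^*$.
\item For all $0\leq i\leq g$ we have
\begin{equation*}
[A_{g-i}^*]_Q=\frac{2^i}{\prod_{j=g-i+1}^g\big\vert\zeta(1-2j)\big\vert}\cdot\ell_{\{g-i+1,\ldots,g\}}
\end{equation*}
in the rational Chow group of $A_g^*$.
\item In the Baily--Borel compactification of an irreducible locally symmetric variety, the homology class of a closed boundary stratum is a nonzero multiple of the tautological class that corresponds to the compact dual of this stratum.
\end{enumerate}
\end{theorem}

Part (ii) is the conjecture of Ekedahl and van der Geer. The power of $2$ reflects our convention for weighting the strata by automorphisms. As further applications of Part (i) we show that $\lambda_g\lambda_{g-1}\cdots\lambda_{g-r}=0$ is the only new relation among the $\lambda$-classes on the locus of torus rank at most $r$ (Theorem~\ref{thm_rank}), and that the proportionality in Part (ii) holds for every single cusp at every congruence level (Corollary~\ref{cor_level}).

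In positive characteristic, Part (i) is a theorem of van der Geer and Looijenga \cite[Theorem 1.1]{vdGL}, who obtain it from the Ekedahl--Oort stratification. Over $\C$, Goresky and Pardon \cite{GP} have lifted the $\lambda$-classes to the complex cohomology of $A_g^*$, and Looijenga \cite{Looijenga_Tate} has shown that their lifts are in general not rational. This does not conflict with Part (i), since the operational Chow ring of a singular variety has no natural cycle map to cohomology \cite{Totaro}. Cusps of the same dimension have been compared with one another by Ma \cite{Ma}, who proves that they are proportional in the Chow groups of symplectic, orthogonal, and unitary modular varieties. Our proof of Part (iii) combines his idea of joining cusps along modular curves with the use of Hecke operators to single out the cohomology of the compact dual, as in the work of Esnault and Harris \cite{EH}.

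\subsection{Chern classes without a vector bundle}\label{intro_examples}
For $g=1$ the formula in Theorem~\ref{thm_main} (ii) says that $\lambda_1$ pushes forward to $\frac1{24}$ times the cusp of the $j$-line. This is the relation given by the discriminant. For $g=2$ we have $\lambda_2=\frac12\lambda_1^2$, and a multiple of $\lambda_1$ comes from an ample line bundle on $A_2^*$, so the usual projection formula is all that one needs.

The first class that is not a polynomial in $\lambda_1$ is $\lambda_3$. Consider $g=4$ and the map $q\colon\Abar_4\rightarrow A_4^*$. The class $\lambda_4$ is represented by a six-dimensional cycle on the boundary of $\Abar_4$. A component $Z$ of this cycle that does not dominate $A_3^*$ satisfies $q_*[Z]=0$. The class $q_*(\lambda_3\cap[Z])$, however, has dimension three and need not vanish for dimension reasons. Theorem~\ref{thm_main} (i) says that it equals $\lambda_3\cap q_*[Z]$ and is therefore zero. Repeating this argument we find, for instance, that the $j$-line in $A_4^*$ has class
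\begin{equation*}
[A_1^*]=2\cdot240\cdot504\cdot480\cdot\ell_{\{2,3,4\}} \ .
\end{equation*}

\section{Semi-abelian schemes and Hodge bundles}\label{section_hodge}

We work over $\C$. Varieties are irreducible, and all Chow groups have rational coefficients. The \emph{Hodge bundle} of a semi-abelian scheme $G$ is $\EE_G=(\Lie G)^\vee$.

\subsection{Toroidal and minimal compactifications}
We recall the following from \cite[Theorems IV.5.7 and V.2.3]{FC}. A smooth toroidal compactification $\Abar_g$ is a smooth and proper Deligne--Mumford stack that carries a semi-abelian scheme $\calG_g$ extending the universal abelian scheme. There is a surjective morphism
\begin{equation*}
q_g\colon\Abar_g\longrightarrow A_g^*=\bigsqcup_{h=0}^gA_h
\end{equation*}
to a projective variety, where $A_h$ is the coarse moduli space of $\calA_h$. It sends a geometric point to the principally polarized abelian part of the corresponding fiber of $\calG_g$. The inclusion of the stratum $A_h$ extends to a finite and injective morphism $\iota\colon A_h^*\rightarrow A_g^*$ onto its closure, which respects the stratifications.

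We set $\lambda_j=c_j(\EE_{\calG_g})$, so that $\lambda_j=0$ for $j>g$, and we write
\begin{equation*}
[A_g^*]_Q=q_{g*}[\Abar_g]\qquad\textrm{and}\qquad\ell_\alpha=q_{g*}\big(\lambda_\alpha\cap[\Abar_g]\big) \ .
\end{equation*}
In order to work with schemes, we fix for every $g$ a smooth projective variety $Y_g$ with a surjective and generically finite morphism to $\Abar_g$. We denote the induced morphism to $A_g^*$ by $\pi_g$. By the projection formula, the pullback $\CH^*(\Abar_g)\rightarrow\CH^*(Y_g)$ is injective, and the same holds over every open substack of $\Abar_g$.

Let $R_g$ be the quotient of $\Q[u_1,\ldots,u_g]$, with $\deg u_j=j$, by the homogeneous components of
\begin{equation*}
(1+u_1+\cdots+u_g)\big(1-u_1+\cdots+(-1)^gu_g\big)-1 \ .
\end{equation*}
This is the rational cohomology ring of the Lagrangian Grassmannian. It satisfies Poincar\'e duality, and the $2^g$ square-free monomials form a basis. We will use the following known results.

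\begin{proposition}\label{prop_known}
Let $g\geq1$.
\begin{enumerate}[(i)]
\item The class $\lambda_g$ vanishes in $\CH^g(\calA_g)$.
\item The assignment $u_j\mapsto\lambda_j$ defines an injective ring homomorphism $R_g\rightarrow\CH^*(\Abar_g)$.
\item With $b_j=\frac12\vert\zeta(1-2j)\vert$ we have $\int_{\Abar_g}\lambda_1\cdots\lambda_g=b_1\cdots b_g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is due to van der Geer \cite{vdG}. Part (ii) is due to van der Geer \cite{vdG} and to Esnault and Viehweg \cite{EV}. Part (iii) is the Hirzebruch--Mumford proportionality theorem \cite{Mumford} with the constant recorded in \cite{vdG}.
\end{proof}

\subsection{Quotients by tori}
It is well known that, over an open stratum $A_h$, the Hodge bundle splits into an abelian and a toric part (see e.g.\ \cite[Section 2]{vdGL}). The toric part is responsible for the vanishing of $\lambda_g$ on the boundary proved in \cite{CMOP}. We need a version of this description that remains valid where the abelian part itself degenerates.

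\begin{lemma}\label{lemma_torus}
Let $G$ and $G'$ be semi-abelian schemes over a smooth projective variety $T$. Suppose that the geometric generic fiber of $G'$ is isomorphic to the quotient of that of $G$ by a subtorus. Then $c(\EE_G)=c(\EE_{G'})$ in $\CH^*(T)$.
\end{lemma}

\begin{proof}
Pullback along a surjective and generically finite morphism of smooth projective varieties is injective on Chow groups. We may therefore pass to a finite extension of the function field and assume that there is an exact sequence
\begin{equation}\label{eq_exact}
0\longrightarrow\GG_m^r\overset{u}{\longrightarrow}G\overset{v}{\longrightarrow}G'\longrightarrow0
\end{equation}
over a dense open subset of $T$. A homomorphism between semi-abelian schemes over a normal noetherian base extends uniquely from a dense open subset \cite[Proposition I.2.7]{FC}. So $u$ and $v$ extend to $T$, and $v\circ u=0$. We claim that \eqref{eq_exact} is exact over every closed point $t\in T$.

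For $n\geq1$ the group schemes $G[n]$ and $G'[n]$ are \'etale and separated over $T$. In particular, the zero section of $G'[n]$ is open and closed, so the kernel $K_n$ of $G[n]\rightarrow G'[n]$ is \'etale and separated over $T$ as well. The $n$-torsion points of $\GG_m^r$ give $n^r$ sections of $K_n$, and the image of each of them is a connected component of $K_n$. Over the generic point these sections are distinct and fill up the fiber. Every connected component of $K_n$ meets the generic fiber, since $K_n$ is \'etale over $T$. Hence $u$ induces an isomorphism $\mu_n^r\times T\simeq K_n$.

It follows that $u_t$ maps the torsion subgroup of $\GG_m^r$ bijectively onto the torsion subgroup of $\ker v_t$. A closed subgroup of a complex semi-abelian variety is the Zariski closure of its torsion points. Thus $u_t$ is injective with image $\ker v_t$, and $v_t$ is surjective for dimension reasons. This proves the claim.

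As we are in characteristic zero, the induced sequence of Lie algebras is exact on every fiber. Dualizing, we obtain an exact sequence of vector bundles $0\rightarrow\EE_{G'}\rightarrow\EE_G\rightarrow\mathcal{O}_T^r\rightarrow0$, and the lemma follows from the Whitney formula.
\end{proof}

\begin{proposition}\label{prop_comparison}
Let $g'\leq g$, and let $\Abar_g$ and $\Abar_{g'}$ be any smooth toroidal compactifications. Let $T$ be a smooth projective variety with morphisms $f\colon T\rightarrow\Abar_g$ and $f'\colon T\rightarrow\Abar_{g'}$ such that $q_g\circ f=\iota\circ q_{g'}\circ f'$. Then $f^*\lambda_j=f'^*\lambda_j$ for all $j$.
\end{proposition}

\begin{proof}
Let $A_h\subseteq A_g^*$ be the stratum that contains the image of the generic point of $T$. Then all of $T$ maps to $\iota(A_h^*)$, and so the projective morphism $T\times_{A_g^*}Y_h\rightarrow T$ is surjective. Choose a closed subvariety of the fiber product that is surjective and generically finite over $T$, and replace $T$ by a resolution of it. We then have a third morphism $f''\colon T\rightarrow\Abar_h$ that induces the same map to $A_g^*$.

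The geometric generic fiber of $f''^*\calG_h$ is an abelian variety, and it is the abelian part of the geometric generic fibers of both $f^*\calG_g$ and $f'^*\calG_{g'}$. Two applications of Lemma~\ref{lemma_torus} give $f^*\lambda_j=f''^*\lambda_j=f'^*\lambda_j$.
\end{proof}

\section{Operational $\lambda$-classes}\label{section_operational}

Let $X$ be a scheme of finite type over $\C$. Following \cite[Chapter 17]{Fulton}, an element of the \emph{operational Chow ring} $\CH^*(X)$ is a collection of operators on $\CH_*(W)$, one for each morphism $W\rightarrow X$, that commute with proper pushforward, flat pullback, and refined Gysin maps. For smooth $X$ this is the usual Chow ring.

With rational coefficients, operational classes satisfy descent along every proper and surjective morphism $\pi\colon Y\rightarrow X$. That is, by a theorem of Kimura \cite[Theorem 2.3]{Kimura}, the sequence
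\begin{equation}\label{eq_Kimura}
0\longrightarrow\CH^*(X)\overset{\pi^*}{\longrightarrow}\CH^*(Y)\xrightarrow{\ p_1^*-p_2^*\ }\CH^*(Y\times_XY)
\end{equation}
is exact.

\begin{theorem}\label{thm_descent}
There are unique classes $\lambda_j\in\CH^j(A_g^*)$ such that
\begin{equation}\label{eq_descent}
(q_g\circ f)^*\lambda_j=c_j\big(f^*\EE_{\calG_g}\big)
\end{equation}
for every morphism $f\colon T\rightarrow\Abar_g$ from a smooth projective variety. They do not depend on the choice of $\Abar_g$, and they have the following properties.
\begin{enumerate}[(i)]
\item For $\iota\colon A_h^*\rightarrow A_g^*$ we have $\iota^*\lambda_j=\lambda_j$. In particular, $\iota^*\lambda_j=0$ for $j>h$.
\item We have $\ell_\alpha=\lambda_\alpha\cap[A_g^*]_Q$ for all $\alpha\subseteq\{1,\ldots,g\}$.
\item The assignment $u_j\mapsto\lambda_j$ defines an injective ring homomorphism $R_g\rightarrow\CH^*(A_g^*)$.
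\end{enumerate}
\end{theorem}

\begin{proof}
Let $T$ be a resolution of an irreducible component of $Y_g\times_{A_g^*}Y_g$. By Proposition~\ref{prop_comparison}, the two pullbacks of $\lambda_j\in\CH^j(Y_g)$ to $T$ agree. The disjoint union of these resolutions is proper and surjective over the fiber product, so $p_1^*\lambda_j=p_2^*\lambda_j$ by the injectivity in \eqref{eq_Kimura}. By the exactness in the middle, $\lambda_j$ is the pullback along $\pi_g$ of a unique class on $A_g^*$.

Now let $f$ be a morphism from a smooth projective variety $T$ to any smooth toroidal compactification of $\calA_g$. After replacing $T$ by a generically finite cover, the induced map $T\rightarrow A_g^*$ lifts to $Y_g$. Then \eqref{eq_descent} follows from Proposition~\ref{prop_comparison}. This also shows the independence of the choice of $\Abar_g$.

For Part (i), let $T$ be a resolution of a component of $Y_g\times_{A_g^*}Y_h$ that dominates $Y_h$. The classes $\iota^*\lambda_j$ and $\lambda_j$ have the same pullback to $T$ by Proposition~\ref{prop_comparison}. Since $T\rightarrow A_h^*$ is proper and surjective, they are equal.

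For Part (ii), let $m$ be the degree of $Y_g\rightarrow\Abar_g$. Operational classes commute with proper pushforward, and so
\begin{equation*}
m\cdot\ell_\alpha=\pi_{g*}\big(\lambda_\alpha\cap[Y_g]\big)=\lambda_\alpha\cap\pi_{g*}[Y_g]=m\cdot\lambda_\alpha\cap[A_g^*]_Q \ .
\end{equation*}
Finally, both $\CH^*(A_g^*)$ and $\CH^*(\Abar_g)$ inject into $\CH^*(Y_g)$, so that Part (iii) follows from Proposition~\ref{prop_known} (ii).
\end{proof}

The vanishing of the top Chern class on each open stratum now has the following consequence.

\begin{corollary}\label{cor_support}
Let $W\rightarrow A_g^*$ be a morphism of finite type, and denote by $W_h\subseteq W$ the reduced preimage of $\iota(A_h^*)$. Let $0\leq h<g$.
\begin{enumerate}[(i)]
\item For $j>h$ the class $\lambda_j$ acts as zero on $\CH_*(W_h)$.
\item For every $z\in\CH_*(W)$ the class $\lambda_{h+1}\cdots\lambda_g\cap z$ lies in the image of $\CH_*(W_h)$.
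\end{enumerate}
\end{corollary}

\begin{proof}
The morphism $A_h^*\rightarrow\iota(A_h^*)$ is proper and surjective. By Theorem~\ref{thm_descent} (i) and \eqref{eq_Kimura}, the restriction of $\lambda_j$ to $\iota(A_h^*)$ is therefore zero for $j>h$. This proves Part (i).

For $1\leq j\leq g$, the restriction of $\lambda_j$ to the open stratum $A_j$ vanishes after pullback to the smooth variety $\pi_j^{-1}(A_j)$, by Theorem~\ref{thm_descent} (i) and Proposition~\ref{prop_known} (i). So it is zero, again by \eqref{eq_Kimura}. Thus, for $z\in\CH_*(W_j)$, the class $\lambda_j\cap z$ restricts to zero on $W_j-W_{j-1}$, and by excision it comes from $\CH_*(W_{j-1})$. Part (ii) follows by applying this for $j=g,g-1,\ldots,h+1$.
\end{proof}

\section{Boundary strata of Siegel modular varieties}\label{section_siegel}

We are now ready to prove the conjecture of Ekedahl and van der Geer. It is the case $\alpha=\emptyset$ of the following theorem, which describes the pushforward of the whole tautological module of a boundary stratum. Recall that $b_j=\frac12\vert\zeta(1-2j)\vert$.

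\begin{theorem}\label{thm_strata}
Let $0\leq h\leq g$ and $\alpha\subseteq\{1,\ldots,h\}$. Then we have
\begin{equation*}
\ell_{\alpha\cup\{h+1,\ldots,g\}}=b_{h+1}\cdots b_g\cdot\iota_*\ell_\alpha
\end{equation*}
in $\CH_*(A_g^*)$, where $\ell_\alpha$ on the right denotes the class on $A_h^*$.
\end{theorem}

\begin{proof}
Let $g\geq1$. By Corollary~\ref{cor_support} (ii), the class $\lambda_g\cap[A_g^*]_Q$ is supported on $\iota(A_{g-1}^*)$. Its dimension is $\frac{g(g+1)}2-g$, which is the dimension of this irreducible variety. Hence
\begin{equation}\label{eq_step}
\lambda_g\cap[A_g^*]_Q=c\cdot\iota_*[A_{g-1}^*]_Q
\end{equation}
for some $c\in\Q$. We apply $\lambda_1\cdots\lambda_{g-1}$ to both sides and take degrees. By Theorem~\ref{thm_descent} (i) and (ii) and Proposition~\ref{prop_known} (iii), this yields $b_1\cdots b_g=c\cdot b_1\cdots b_{g-1}$, so that $c=b_g$. This recovers the case $i=1$ treated in \cite{EvdG}.

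We now fix $h$ and use induction on $g$, the case $g=h$ being trivial. For $g>h$ set $\beta=\alpha\cup\{h+1,\ldots,g-1\}$ and apply the operational class $\lambda_\beta$ to \eqref{eq_step}. By Theorem~\ref{thm_descent} (i) and (ii) we find
\begin{equation*}
\ell_{\beta\cup\{g\}}=b_g\cdot\lambda_\beta\cap\iota_*[A_{g-1}^*]_Q=b_g\cdot\iota_*\big(\lambda_\beta\cap[A_{g-1}^*]_Q\big)=b_g\cdot\iota_*\ell_\beta \ .
\end{equation*}
The induction hypothesis for the class $\ell_\beta$ on $A_{g-1}^*$ completes the proof.
\end{proof}

\begin{remark}
The cycles in Theorem~\ref{thm_strata} are defined over $\Q$, and rational Chow groups inject under extension of the base field. The identity therefore holds over every field of characteristic zero.
\end{remark}

For $0\leq r<g$, denote by $\Abar_g^{\leq r}\subseteq\Abar_g$ the open substack over which $\calG_g$ has torus rank at most $r$. The next theorem is due to van der Geer \cite{vdG} for $r=0$. For $r=1$ it is part of the description of the tautological ring of the rank one partial compactification given by Bae, Feusi, Iribar L\'opez, and Molcho \cite{BFIM}.

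\begin{theorem}\label{thm_rank}
The kernel of $R_g\rightarrow\CH^*\big(\Abar_g^{\leq r}\big)$ is the ideal generated by $u_{g-r}\cdots u_g$. In particular, the $\lambda$-classes generate a subring of dimension $2^g-2^{g-r-1}$.
\end{theorem}

\begin{proof}
Set $h=g-r-1$ and $W=Y_g$, so that the preimage of $\Abar_g^{\leq r}$ is $W-W_h$. By excision, the kernel $I$ consists of those $a\in R_g$ for which $a\cap[W]$ comes from $\CH_*(W_h)$. By Corollary~\ref{cor_support} (ii), it contains the ideal generated by $u_{h+1}\cdots u_g$. This ideal contains $2^h$ square-free monomials and so has dimension at least $2^h$.

On the other hand, Corollary~\ref{cor_support} (i) and Proposition~\ref{prop_known} (ii) show that $I$ is annihilated by the ideal $J=(u_{h+1},\ldots,u_g)$. By Poincar\'e duality, the annihilator of $J$ in $R_g$ has dimension $\dim R_g/J=\dim R_h=2^h$. The two bounds together prove the theorem.
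\end{proof}

Let $\Gamma\subseteq\Sp_{2g}(\Z)$ be a congruence subgroup, and let $A_\Gamma^*$ be the Satake compactification of the associated Siegel modular variety. The $\lambda$-classes act on its Chow groups through the finite morphism $A_\Gamma^*\rightarrow A_g^*$. A \emph{cusp of genus $h$} is the closure of a boundary stratum that lies over $A_h$.

\begin{corollary}\label{cor_level}
The class of every cusp of genus $h$ in $\CH_*(A_\Gamma^*)$ is a nonzero rational multiple of $\lambda_{h+1}\cdots\lambda_g\cap[A_\Gamma^*]$.
\end{corollary}

\begin{proof}
The class $z=\lambda_{h+1}\cdots\lambda_g\cap[A_\Gamma^*]$ has dimension $\frac{h(h+1)}2$. By Corollary~\ref{cor_support} (ii) it is therefore a linear combination of the cusps of genus $h$. It is nonzero, because $\lambda_1\cdots\lambda_h\cap z$ has positive degree by Proposition~\ref{prop_known} (iii). By the theorem of Ma \cite{Ma}, any two cusps of $A_\Gamma^*$ of the same dimension span the same line in $\CH_*(A_\Gamma^*)$, and so this line is spanned by $z$.
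\end{proof}

\section{Boundary strata of locally symmetric varieties}\label{section_general}

The proof of Theorem~\ref{thm_strata} starts from the vanishing of $\lambda_g$ on $\calA_g$, for which we have no substitute in the Chow ring of a general locally symmetric variety. In this section we work in homology instead, where Hecke operators can take its place. Homology and cohomology have complex coefficients.

\subsection{Tautological homology classes}
Let $\mathbf{G}$ be a connected semisimple $\Q$-simple algebraic group over $\Q$ whose symmetric space $D$ is a Hermitian symmetric domain, and let $\check{D}\supseteq D$ be the compact dual. Write $G$ for the identity component of $\mathbf{G}(\R)$ and $G_\Q=G\cap\mathbf{G}(\Q)$, which is a dense subgroup of $G$. Let $\Gamma\subseteq G_\Q$ be a neat arithmetic subgroup and $X=\Gamma\backslash D$. We denote by $q\colon\Xbar\rightarrow X^*$ the map from a smooth projective toroidal compactification, with normal crossing boundary, to the Baily--Borel compactification.

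Let $\Omega$ be the algebra of $G$-invariant complex differential forms on $D$. Evaluation at a base point identifies $\Omega$ with the algebra of invariant forms on $\check{D}$, and hence with $H^*(\check{D})$. Every element of $\Omega$ is a polynomial in the Chern forms of automorphic vector bundles. We use the following three results.
\begin{enumerate}[(a)]
\item By Mumford \cite[Theorems 1.4 and 3.1]{Mumford}, the invariant metrics on automorphic vector bundles are good on $\Xbar$. Consequently every $\omega\in\Omega$ defines a closed current on $\Xbar$, and its class $\theta(\omega)\in H^*(\Xbar)$ is the corresponding polynomial in the Chern classes of the canonical extensions. Let $\Ybar$ be a smooth normal crossing compactification of a variety $Y$, and let $f\colon\Ybar\rightarrow\Xbar$ be a morphism with $f(Y)\subseteq X$. By the Schwarz lemma, $f$ pulls back good metrics to good metrics, so that $f^*\theta(\omega)$ is the class of the current $f^*\omega$.
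\item By Goresky and Pardon \cite{GP}, for every $\omega\in\Omega$ there is a class $\widetilde{\omega}\in H^*(X^*)$ with $q^*\widetilde{\omega}=\theta(\omega)$.
\item By Looijenga \cite{Looijenga_L2} and Saper and Stern \cite{SS}, the intersection cohomology of $X^*$ is the finite-dimensional space $\calH$ of square-integrable harmonic forms on $X$. By Weber \cite{Weber}, the image of the resulting natural map $\rho\colon\calH\rightarrow H_*(X^*)$ is $V=q_*H_*(\Xbar)$.
\end{enumerate}
Note that $V$ contains the classes of all subvarieties of $X^*$, since $q$ is projective and surjective.

\begin{definition}
The \emph{tautological class} associated to $\omega\in\Omega=H^*(\check{D})$ is
\begin{equation*}
\tau(\omega)=q_*\big(\theta(\omega)\cap[\Xbar]\big)\in H_*(X^*) \ .
\end{equation*}
\end{definition}

By (a), one may compute $\tau(\omega)$ from the current $\omega$ on any normal crossing compactification that dominates $\Xbar$. In particular it does not depend on $\Xbar$. By (a) and (b) we have
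\begin{equation}\label{eq_pairing}
\big\langle\widetilde{\eta},\tau(\omega)\big\rangle=\int_X\eta\wedge\omega
\end{equation}
for all $\eta,\omega\in\Omega$. Since $\Omega$ satisfies Poincar\'e duality, it follows that $\tau$ is injective.

\subsection{Hecke operators}
Given $\gamma\in G_\Q$, choose a subgroup $\Gamma'\subseteq\Gamma\cap\gamma^{-1}\Gamma\gamma$ that is normal and of finite index $d$ in $\Gamma$, and set $X'=\Gamma'\backslash D$. The identity and $\gamma$ induce finite morphisms $p_1,p_2\colon X'^*\rightarrow X^*$. Both have degree $d$, as one sees by comparing volumes. Since $p_1$ is the quotient by $\Gamma/\Gamma'$, for every $z\in H_*(X^*)$ there is a unique $\Gamma/\Gamma'$-invariant class $p_1^*z$ with $p_{1*}p_1^*z=d\cdot z$. We set
\begin{equation*}
T_\gamma=\tfrac1d\cdot p_{2*}\circ p_1^* \ .
\end{equation*}
The same formula defines the usual normalized Hecke operator on $\calH$, whose adjoint is $T_{\gamma^{-1}}$.

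The map $\rho$ commutes with $T_\gamma$, because it commutes with deck transformations and with the pushforwards $p_{j*}$. Indeed, the identification in (c) comes from an isomorphism of complexes of sheaves, and a morphism from the direct image of the intersection complex of $X'^*$ to the intersection complex or to the (suitably shifted) dualizing complex of $X^*$ is determined by its restriction to $X$.

The following proposition is in the spirit of the argument of Esnault and Harris \cite{EH}.

\begin{proposition}\label{prop_invariant}
A class in $V$ lies in $\tau(\Omega)$ if and only if it is fixed by $T_\gamma$ for all $\gamma\in G_\Q$.
\end{proposition}

\begin{proof}
Let $\omega\in\Omega$ and write $\tau'(\omega)$ for the associated tautological class on $X'^*$. It is invariant under $\Gamma/\Gamma'$, since it does not depend on the choice of a compactification. We may compute it on a normal crossing compactification of $X'$ to which $p_1$ and $p_2$ extend as morphisms to $\Xbar$. As $p_1^*\omega=p_2^*\omega=\omega$, we obtain $p_{j*}\tau'(\omega)=d\cdot\tau(\omega)$ from (a) and the projection formula. Thus $p_1^*\tau(\omega)=\tau'(\omega)$ and $T_\gamma\tau(\omega)=\tau(\omega)$.

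Since $\tau$ is injective, it remains to show that the space of fixed classes in $V$ has dimension at most $\dim\Omega$. The kernel of $\rho$ is stable under the operators $T_\gamma$, and this set of operators is closed under taking adjoints. So the orthogonal complement of the kernel is stable too, and every fixed class in $V$ lifts to a fixed form $\omega\in\calH$. For such a form we have
\begin{equation*}
\langle p_1^*\omega,p_2^*\omega\rangle=d\cdot\langle T_\gamma\omega,\omega\rangle=d\cdot\Vert\omega\Vert^2=\Vert p_1^*\omega\Vert^2=\Vert p_2^*\omega\Vert^2 \ ,
\end{equation*}
and therefore $p_1^*\omega=p_2^*\omega$. In other words, the pullback of $\omega$ to $D$ is invariant under every $\gamma\in G_\Q$. By density it is invariant under $G$, that is, $\omega\in\Omega$.
\end{proof}

\subsection{Classes of cusps}
Let $F\neq D$ be a rational boundary component of $D$. Its \emph{cusp} $Z_F\subseteq X^*$ is the closure of the image of $F$. Let $\mathbf{P}\subseteq\mathbf{G}$ be the rational parabolic subgroup that stabilizes $F$, let $\mathfrak{w}$ be the Lie algebra of its unipotent radical, and let $\mathfrak{u}$ be the center of $\mathfrak{w}$.

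We recall the following from \cite[Chapter III, Sections 3 and 4]{AMRT}. Every point $o\in D$ determines a homomorphism $\varphi\colon\SL_2(\R)\rightarrow G$, that is, an $\mathfrak{sl}_2$-triple $(N,H,N^-)$, with these properties:
\begin{itemize}
\item The centralizer $L$ of $H$ is a Levi subgroup of $\mathbf{P}_\R$, and $H$ acts by $2$ on $\mathfrak{u}$ and by $1$ on $\mathfrak{w}/\mathfrak{u}$. The element $N$ lies in an open cone $C(F)\subseteq\mathfrak{u}_\R$ on which the identity component of $L(\R)$ acts transitively.
\item Let $M$ be the identity component of the centralizer of $\varphi$ in $G$. Its orbit $F_o=M\cdot o$ is a totally geodesic Hermitian subdomain of $D$. With $\HH$ denoting the upper half-plane, the map
\begin{equation*}
\Phi\colon\HH\times F_o\longrightarrow D,\qquad(s\cdot i,y)\longmapsto\varphi(s)\cdot y
\end{equation*}
is holomorphic and equivariant for $\SL_2(\R)\times M$.
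\item As $t\rightarrow\infty$, the point $\Phi(it,y)$ converges in the Satake topology to a point of $F$. This defines an $M$-equivariant isomorphism $F_o\simeq F$.
\end{itemize}
These data are equivariant for the identity component of $\mathbf{P}(\R)$, which acts transitively on $D$. We write $\sigma_F\in H^*(\check{D})$ for the Poincar\'e dual of the compact dual $\check{F}_o\subseteq\check{D}$ of $F_o$. It does not depend on $o$.

The next lemma is a homological form, for arbitrary $\mathbf{G}$, of the construction used by Ma \cite{Ma} for classical groups.

\begin{lemma}\label{lemma_sliding}
Let $F$ be as above.
\begin{enumerate}[(i)]
\item There is a point $o\in D$ such that $Y=(\Gamma\cap M)\backslash F_o$ is a locally symmetric variety and such that, for a smooth normal crossing compactification $\Ybar$, the natural map $Y\rightarrow X$ extends to a morphism $f\colon\Ybar\rightarrow X^*$ with $f_*[\Ybar]$ a positive multiple of $[Z_F]$.
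\item For every $\gamma\in G_\Q$ the class $[Z_{\gamma F}]$ is a positive multiple of $[Z_F]$ in $H_*(X^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf{P}^-$ be any rational parabolic subgroup opposite to $\mathbf{P}$. The unipotent radical of $\mathbf{P}_\R$ acts transitively on Levi subgroups, so we may choose $o$ such that $L=(\mathbf{P}\cap\mathbf{P}^-)_\R$. Moving $o$ by an element of $L(\R)$, we may further assume that $N$ is a rational point of $C(F)$. The element $H$ is rational, since it is the only element of the center of $\Lie L$ with the given action on $\mathfrak{u}$ and $\mathfrak{w}/\mathfrak{u}$. The element $N^-$ is determined by $N$ and $H$, so it is rational too. Thus $\varphi$ and its centralizer are defined over $\Q$. In particular, $Y$ is a locally symmetric variety, and the isomorphism $F_o\simeq F$ induces a finite surjection from $Y$ onto the image of $F$ in $X^*$.

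Choose a torsion-free subgroup $\Gamma_1\subseteq\SL_2(\Z)$ of finite index with $\varphi(\Gamma_1)\subseteq\Gamma$, and let $B$ be the smooth compactification of $\Gamma_1\backslash\HH$. Then $\Phi$ induces a holomorphic map $(\Gamma_1\backslash\HH)\times Y\rightarrow X$. By Borel's extension theorem \cite{Borel}, a holomorphic map to $X$ extends across a normal crossing divisor as a map to $X^*$. So we obtain a morphism
\begin{equation*}
\overline{\Phi}\colon B\times\Ybar\longrightarrow X^* \ .
\end{equation*}
The class $\overline{\Phi}_*[\{b\}\times\Ybar]$ does not depend on $b\in B$. At the image of $i\in\HH$ it is $f_*[\Ybar]$, and at the cusp $\infty$ it is a positive multiple of $[Z_F]$. This proves Part (i).

Let $s\in\SL_2(\Z)$ be the standard Weyl element and $F^-=\varphi(s)F$. The stabilizer of $F^-$ is $\mathbf{P}^-$. By equivariance, at the cusp $0=s\cdot\infty$ the above class is a positive multiple of $[Z_{F^-}]$. This shows that every rational parabolic subgroup opposite to $\mathbf{P}$ is $G_\Q$-conjugate to $\mathbf{P}$, and it proves Part (ii) whenever $F$ and $\gamma F$ have opposite stabilizers.

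For arbitrary $\gamma$, the elements $\delta\in\mathbf{G}$ for which $\delta\mathbf{P}\delta^{-1}$ is opposite to both $\mathbf{P}$ and $\gamma\mathbf{P}\gamma^{-1}$ form a non-empty Zariski open subset. Since $G_\Q$ is Zariski dense, it contains such an element $\delta$. Both $[Z_F]$ and $[Z_{\gamma F}]$ are then positive multiples of $[Z_{\delta F}]$.
\end{proof}

\begin{theorem}\label{thm_general}
For every rational boundary component $F\neq D$ there is a constant $c\neq0$ such that
\begin{equation*}
[Z_F]=c\cdot\tau(\sigma_F)
\end{equation*}
in $H_*(X^*)$.
\end{theorem}

\begin{proof}
Let $k=\dim F$ and $\gamma\in G_\Q$. The class $p_1^*[Z_F]$ is a multiple of the sum of the cusps of $X'^*$ over $Z_F$. So $T_\gamma[Z_F]$ is a linear combination of the cusps of $G_\Q$-translates of $F$, and by Lemma~\ref{lemma_sliding} (ii) we have $T_\gamma[Z_F]=a\cdot[Z_F]$ for some $a$.

Let $\xi\in H^2(X^*)$ be the class of the ample $\Q$-line bundle of Baily and Borel, which extends the canonical bundle of $X$. It satisfies $p_1^*\xi=p_2^*\xi$, and therefore
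\begin{equation*}
\big\langle\xi^k,T_\gamma[Z_F]\big\rangle=\tfrac1d\big\langle p_1^*\xi^k,p_1^*[Z_F]\big\rangle=\big\langle\xi^k,[Z_F]\big\rangle>0 \ .
\end{equation*}
Hence $a=1$. By Proposition~\ref{prop_invariant} there is a form $\omega\in\Omega$ with $[Z_F]=\tau(\omega)$, and it is homogeneous because $\tau$ is injective.

To identify $\omega$, take $f\colon\Ybar\rightarrow X^*$ as in Lemma~\ref{lemma_sliding} (i), with $f_*[\Ybar]=e\cdot[Z_F]$ and $e>0$. After blowing up the boundary of $\Ybar$ we may assume that $f$ lifts to $\Xbar$. For every $\eta\in\Omega$ of degree $2k$, Equation~\eqref{eq_pairing} together with (a) and (b) gives
\begin{equation*}
e\cdot\int_X\eta\wedge\omega=\big\langle\widetilde{\eta},f_*[\Ybar]\big\rangle=\int_Y\eta \ .
\end{equation*}
The two integrands are invariant forms of top degree on $D$ and on $F_o$ respectively, and both $X$ and $Y$ have finite volume. So, up to nonzero factors that do not depend on $\eta$, the left side is $\int_{\check{D}}\eta\wedge\omega$ and the right side is $\int_{\check{F}_o}\eta=\int_{\check{D}}\eta\wedge\sigma_F$. By Poincar\'e duality on $\check{D}$, the class $\omega$ is a nonzero multiple of $\sigma_F$.
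\end{proof}

\begin{example}
For $\mathbf{G}=\Sp_{2g}$ the compact dual is the Lagrangian Grassmannian. If $F$ has genus $h$, then $\check{F}_o$ consists of the Lagrangian subspaces that contain a fixed isotropic subspace of dimension $g-h$. Its class is $u_{h+1}\cdots u_g$, in agreement with Theorem~\ref{thm_strata}. For a unitary group of signature $(p,q)$ over an imaginary quadratic field and a cusp of signature $(p-r,q-r)$, the class $\sigma_F$ is that of the Schubert variety $\mathrm{Gr}(p-r,p+q-2r)$ in $\mathrm{Gr}(p,p+q)$.
\end{example}

\begin{remark}
By Corollary~\ref{cor_level}, the identity in Theorem~\ref{thm_general} holds in the Chow group for congruence subgroups of $\Sp_{2g}(\Z)$. We do not know whether this is so for congruence subgroups of an arbitrary group $\mathbf{G}$.
\end{remark}

\begin{thebibliography}{AMRT10}

\bibitem[AMRT10]{AMRT}
A.~Ash, D.~Mumford, M.~Rapoport, and Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, second ed., Cambridge University Press, 2010.

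\bibitem[BFIM26]{BFIM}
Y.~Bae, J.~Feusi, A.~Iribar L\'opez, and S.~Molcho, \emph{Weight decomposition for toroidal abelian fibrations}, arXiv:2608.14337.

\bibitem[Bor72]{Borel}
A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem[CMOP24]{CMOP}
S.~Canning, S.~Molcho, D.~Oprea, and R.~Pandharipande, \emph{Tautological projection for cycles on the moduli space of abelian varieties}, preprint, 2024.

\bibitem[EvdG05]{EvdG}
T.~Ekedahl and G.~van der Geer, \emph{Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, Duke Math. J. \textbf{129} (2005), 187--199; arXiv:math/0402274.

\bibitem[EH18]{EH}
H.~Esnault and M.~Harris, \emph{Chern classes of automorphic vector bundles, II}, arXiv:1801.08219.

\bibitem[EV02]{EV}
H.~Esnault and E.~Viehweg, \emph{Chern classes of Gauss--Manin bundles of weight 1 vanish}, $K$-Theory \textbf{26} (2002), 287--305.

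\bibitem[FC90]{FC}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[vdG99]{vdG}
G.~van der Geer, \emph{Cycles on the moduli space of abelian varieties}, Moduli of curves and abelian varieties, Vieweg, 1999, 65--89.

\bibitem[vdGL21]{vdGL}
G.~van der Geer and E.~Looijenga, \emph{Lifting Chern classes by means of Ekedahl--Oort strata}, Tunis. J. Math. \textbf{3} (2021), 469--480.

\bibitem[GP02]{GP}
M.~Goresky and W.~Pardon, \emph{Chern classes of automorphic vector bundles}, Invent. Math. \textbf{147} (2002), 561--612.

\bibitem[Kim92]{Kimura}
S.~Kimura, \emph{Fractional intersection and bivariant theory}, Comm. Algebra \textbf{20} (1992), 285--302.

\bibitem[Loo88]{Looijenga_L2}
E.~Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. \textbf{67} (1988), 3--20.

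\bibitem[Loo17]{Looijenga_Tate}
E.~Looijenga, \emph{Goresky--Pardon lifts of Chern classes and associated Tate extensions}, Compos. Math. \textbf{153} (2017), 1349--1371.

\bibitem[Ma19]{Ma}
S.~Ma, \emph{Rational equivalence of cusps}, arXiv:1902.08381.

\bibitem[Mum77]{Mumford}
D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977), 239--272.

\bibitem[SS90]{SS}
L.~Saper and M.~Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. (2) \textbf{132} (1990), 1--69.

\bibitem[Tot14]{Totaro}
B.~Totaro, \emph{Chow groups, Chow cohomology, and linear varieties}, Forum Math. Sigma \textbf{2} (2014), e17.

\bibitem[Web04]{Weber}
A.~Weber, \emph{Pure homology of algebraic varieties}, Topology \textbf{43} (2004), 635--644.

\end{thebibliography}

\end{document}
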